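\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Le}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Th}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eq}[1]{\begin{equation}#1\end{equation}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\spn}{span}

\title{The exact dimension of measures\\ with anisotropic differential constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We find the least possible Hausdorff dimension of a measure that solves an anisotropically homogeneous constant coefficient system of constant rank. The lower bound needs no rank condition and allows lower order terms. The answer is an explicit rational number. In general it is not an integer, so flat measures are not extremal. For example, let $m_1\geq\ldots\geq m_d$. If $\sum_j(-1)^{m_j}\partial_j^{2m_j}f$ and all $\partial_i^{m_i}\partial_j^{m_j}f$, $i<j$, are measures, then their dimension is at least $m_2/m_1+\ldots+m_d/m_{d-1}$, and this value is attained.
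\end{abstract}

\section{Introduction}
The lower Hausdorff dimension of a locally finite, possibly vector-valued, Borel measure $\mu$ on $\R^d$ is the number
\eq{\dim\mu=\inf\{\dim F\mid F\text{ is a Borel set and }\mu(F)\ne0\},}
where $\dim F$ is the Hausdorff dimension of $F$. For a finite non-negative measure, two classical conditions imply $\dim\mu\geq\alpha$, see~\cite{Mattila}. Frostman's condition asks that every ball of radius $r$ have mass $O(r^\alpha)$. The energy condition asks that $\iint|x-y|^{-\alpha}\,d\mu(x)\,d\mu(y)$ be finite. A version of Frostman's condition for signed measures leads to the following result.

\begin{Th}[\cite{SW},~\cite{Dob}]\label{old}
Let $m_1,\ldots,m_d$ be natural numbers. If $\partial_1^{m_1}f,\ldots,\partial_d^{m_d}f$ are measures of bounded variation, then their dimension is at least $d-1$. Moreover, they vanish on sets of zero $\mathcal H^{d-1}$ measure.
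\end{Th}

The first assertion is due to Stolyarov and Wojciechowski and the second to Dobronravov. Behind this theorem is a general question that goes back to~\cite{RW}: what is the least dimension of a measure that solves a given system $A(D)\mu=0$?

The simplest singular solutions are flat, that is, they are products of a constant vector and the Lebesgue measure on a subspace. For systems homogeneous in the usual sense, Arroyo-Rabasa, De Philippis, Hirsch, and Rindler conjectured that flat solutions have the least dimension (Conjecture~1.6 in~\cite{APHR}, see also~\cite{AW}). They proved a lower bound that confirms this for first order systems and for scalar second order operators. Their bound was extended to Fourier constraints in~\cite{St1}, and a martingale model of the problem was solved in~\cite{ASW}.

The isotropic theory sees only the terms of top order, so it does not explain Theorem~\ref{old}. Indeed, if $m_1>m_2$, the top order part of the equation $\partial_1^{m_1}\mu_2=\partial_2^{m_2}\mu_1$ does not contain $\mu_1$. The results we know of for general anisotropic constraints are qualitative. In~\cite{St2}, the absence of delta measures among the solutions is shown to give a positive, but not explicit, bound for the dimension. In~\cite{DGMV}, the theorem of~\cite{DPR} on the singular part of a solution is extended to Carnot groups.

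Theorem~\ref{old} suggests that flat measures are extremal in the anisotropic setting as well. We show that they are not, and we compute the least dimension for every anisotropically homogeneous system of constant rank.

We write $X\lesssim Y$ if $X\leq CY$ with $C$ independent of the variables in question, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. We set $D=-i\partial$ and $\hat\mu(\xi)=\int e^{-ix\cdot\xi}\,d\mu(x)$, and denote the support of $\hat\mu$ by $\spec\mu$.

\section{Statement of results}
Fix natural numbers $a_1,\ldots,a_d$, let $|a|=\sum a_i$, and put
\eq{\delta_rx=(r^{a_1}x_1,\ldots,r^{a_d}x_d),\qquad \|x\|=\max_i|x_i|^{1/a_i},\qquad B_r=\{x\mid\|x\|\leq r\}.}
The function $\|\cdot\|$ satisfies the triangle inequality. The Euclidean norm of a point $x$ is $|x|$.

A polynomial $P$ is homogeneous of degree $k$ if $P(\delta_r\xi)=r^kP(\xi)$ for all $r>0$. A non-zero vector $v$ has weight $q$ if $\delta_rv=r^qv$. A linear subspace $L\subset\R^d$ is homogeneous if $\delta_rL=L$. Such a subspace has an orthonormal basis of vectors that have weights. We denote the sum of these weights by $w(L)$.

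\begin{Def}
A constraint is a matrix $A(\xi)$ with $N$ columns whose $j$-th row $A_j$ consists of complex homogeneous polynomials of degree $k_j\geq1$. For $\lambda\in\Co^N$ and a coordinate subspace $E\subset\R^d$, set $V_\lambda=\{\xi\in\R^d\mid A(\xi)\lambda=0\}$ and
\eq{c_\lambda(E)=\min\{w(E)-w(L)\mid L\text{ is a homogeneous subspace},\ L\subset E\cap V_\lambda\}.}
\end{Def}

The dimension may be measured with respect to a second anisotropy $b\in(0,\infty)^d$ at no extra cost. A $b$-box of size $r$ is a product of intervals of lengths $r^{b_1},\ldots,r^{b_d}$. Let $\dim_bF$ be the infimum of all $s>0$ such that $F$ can be covered by $b$-boxes of sizes $r_1,r_2,\ldots$ with $\sum r_j^s$ arbitrarily small. Let $|b|=\sum b_i$.

\begin{Def}
For $t>0$, let $E_t=\spn\{e_i\mid b_i\geq ta_i\}$. The critical dimension of $\lambda$ is
\eq{\kappa_b(\lambda)=\int\limits_0^\infty c_\lambda(E_t)\,dt.}
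\end{Def}

The usual Hausdorff dimension corresponds to $b=(1,\ldots,1)$, and in this case we omit the index $b$. If $a_1\leq\ldots\leq a_d$, then
\eq{\label{kappa}
\kappa(\lambda)=\sum_{j=1}^d\Big(\frac1{a_j}-\frac1{a_{j+1}}\Big)\,c_\lambda\big(\spn\{e_1,\ldots,e_j\}\big),\qquad\text{where }\frac1{a_{d+1}}=0.}

\begin{Th}\label{lower}
Let $A$ be a constraint and let $\mu$ be a $\Co^N$-valued measure of locally bounded variation on an open set $U\subset\R^d$. Assume that for every $j$
\eq{\label{system}A_j(D)\mu=\sum_{a\cdot\beta<k_j}\partial^\beta\sigma_{j\beta},}
where the $\sigma_{j\beta}$ are measures of locally bounded variation. Then, for any Borel set $F\subset U$,
\eq{\kappa_b\Big(\frac{d\mu}{d|\mu|}(x)\Big)\leq\dim_bF\quad\text{for $|\mu|$-almost every }x\in F.}
\end{Th}

\begin{Th}\label{sharp}
Assume that the rank of the constraint $A(\xi)$ is constant on $\R^d\setminus\{0\}$. Let $\lambda\ne0$ and $\kappa_b(\lambda)<|b|$. There exist a Borel set $F$ with $\dim_bF=\kappa_b(\lambda)$, a probability measure $\nu$ concentrated on $F$, and $g\in L_1(\R^d,\Co^N)$ such that the measure $\mu=\lambda\nu+g$ solves $A(D)\mu=0$. Moreover, $0\notin\spec\mu$.
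\end{Th}

In the remaining case $\kappa_b(\lambda)=|b|$, the solution $\lambda\,dx$ is extremal. So, for every constraint of constant rank,
\eq{\min\{\dim\mu\mid A(D)\mu=0,\ \mu\ne0\}=\min_{\lambda\ne0}\kappa(\lambda).}

If all the $a_i$ equal one, only the last term in~\eqref{kappa} survives, and Theorem~\ref{lower} gives the dimension bound conjectured in~\cite{APHR}. Otherwise different terms may be minimized by different subspaces $L$. A flat measure uses only one subspace, whereas a fractal measure can use each of them on its own range of scales. The next theorem shows how large the gain may be.

\begin{Th}\label{example}
Let $d\geq2$ and let $m_1\geq\ldots\geq m_d$ be natural numbers. Consider all non-zero vector measures of bounded variation whose components have the form
\eq{\label{hess}\sum_{j=1}^d(-1)^{m_j}\partial_j^{2m_j}f,\qquad \partial_i^{m_i}\partial_j^{m_j}f,\quad i<j,}
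where $f$ is a distribution. The least dimension of such a measure equals
\eq{\label{answer}\frac{m_2}{m_1}+\frac{m_3}{m_2}+\ldots+\frac{m_d}{m_{d-1}}.}
\end{Th}

Every rational number in $(0,d-1]$ has the form~\eqref{answer}. On the other hand, all flat solutions of the corresponding constraint have dimension at least $d-1$.

Theorem~\ref{lower} rests on an energy estimate for non-negative measures. In the next two lemmas, $P\ne0$ is a real homogeneous polynomial of degree $k\geq1$, and
\eq{c(P)=\min\{|a|-w(L)\mid L\text{ is a homogeneous subspace},\ P|_L=0\}.}

\begin{Le}\label{energy}
Let $k\geq|a|$ and $0<\alpha<c(P)$. Let $\nu$ be a non-negative measure on $\R^d$ of mass at most one such that
\eq{\label{decay}|P(\xi)\hat\nu(\xi)|\leq M(1+\|\xi\|)^{k-|a|},\qquad\xi\in\R^d.}
Then $(\nu\times\nu)\{(x,y)\mid\|x-y\|\leq r\}\leq Cr^\alpha$ for all $r>0$, where $C$ depends only on $a$, $P$, $\alpha$, and $M$.
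\end{Le}

We deduce it from the fact that a positive approximate solution correlates with many of its shifts. Let $\psi(x)=\exp(-\sqrt{1+|x|^2})$.

\begin{Le}\label{corr}
Let $0<\alpha<c(P)$ and $C_0>0$. There exists $\eta>0$ with the following property. If $u$ is the convolution of $\psi$ with a non-zero finite non-negative measure and $\|P(D)u\|_{L_2}\leq\eta\|u\|_{L_2}$, then for some $K\geq2$
\eq{\label{correq}\int\limits_{B_K}\int\limits_{\R^d}u(y)u(x+y)\,dy\,dx\geq C_0K^\alpha\|u\|_{L_2}^2.}
\end{Le}

The main step in the proof is Lemma~\ref{laws} below. It says that the quadratic conservation laws of a stationary positive solution carry energy in all directions orthogonal to some subspace of $\{P=0\}$. Several other ingredients are borrowed. The passage to a stationary limit is in the spirit of~\cite{Fur}. Definition~\ref{bal} is a form of the mass transport principle, see~\cite{AL}. Lemma~\ref{mono} imitates the monotonicity formula for varifolds from~\cite{Allard}. Blow-ups of the form $\lambda\nu$, $\nu\geq0$, are used as in~\cite{DPR} and~\cite{St1}. The summation over scales adapts the local entropy averages of~\cite{HS}. The measure $\nu$ in Theorem~\ref{sharp} is a generalized Riesz product.

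Section~\ref{S3} is devoted to Lemma~\ref{corr}. Lemma~\ref{energy} and Theorems~\ref{lower} and~\ref{sharp} are proved in Section~\ref{S4}. Theorem~\ref{example} and other special cases are treated in Section~\ref{S5}.

\section{Construction of conservation laws}\label{S3}
For every multi-index $\beta$ we have $|\partial^\beta\psi|\leq C_\beta\psi$. Convolution with a non-negative measure preserves these inequalities. Let $\Omega$ be the set of all smooth positive functions $u$ on $\R^d$ such that $u(0)=1$ and $|\partial^\beta u|\leq C_\beta u$ for all $\beta$. These functions satisfy
\eq{\label{harnack}u(x+y)\leq e^{C|y|}u(x).}
Hence $\Omega$ is a compact subset of the metrizable space $C^\infty(\R^d)$. The normalized shifts $T_yu=u(\cdot+y)/u(y)$ define a continuous action of $\R^d$ on $\Omega$.

\begin{Def}\label{bal}
A field is a continuous function $g\colon\Omega\times\R^d\to\Co$ such that
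\eq{g(u,x+y)=u(y)^2g(T_yu,x).}
A Borel probability measure $\Pb$ on $\Omega$ is called balanced if, for every field $g$, the expectation $\E g(u,x)$ does not depend on $x$.
\end{Def}

We write $g(x)$ for $g(u,x)$ and $\E g$ for the common value of these expectations. For fixed $y$ and $z$, the product $\partial^\beta u(x+y)\,\partial^{\beta'}u(x+z)$ is a field. The class of fields is closed under linear combinations, shifts in $x$, and convolutions with compactly supported measures. It also contains $|g_1|$, $g_1g_2/g_3$, and $\sqrt{g_3g_4}$ whenever the $g_i$ are fields and $g_3,g_4>0$. Note that $\E u^2=1$. Balanced measures form a weakly compact convex set. We call its extreme points ergodic.

Let $\chi_K$ be the uniform probability density on the Euclidean ball $\{|x|\leq K\}$.

\begin{Le}\label{erg}
Let $\Pb$ be ergodic and let $g$ be a real field with $\E g=0$. Then $\E|g*\chi_K|\to0$ as $K\to\infty$.
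\end{Le}
\begin{proof}
If $g=h(\cdot+y)-h$ for a field $h$, then
$$\E|g*\chi_K|\leq\|\chi_K(\cdot+y)-\chi_K\|_{L_1}\E|h|\to0.$$
Also, $\E|g*\chi_K|\leq\E|g|$ for every field $g$. So it suffices to show that $g(0)$ lies in the closed linear span of the functions $h(y)-h(0)$ in the real space $L_1(\Pb)$.

Let $\phi\in L_\infty(\Pb)$ annihilate all these functions. For small $\eps$, both measures $(1\pm\eps(\phi-\E\phi))\Pb$ are balanced. Since $\Pb$ is an extreme point, $\phi$ is constant, and therefore it annihilates $g(0)$. It remains to apply the Hahn--Banach theorem.
\end{proof}

Let $\gamma(x)=\E u(x)$. This function is smooth and positive. If $\Pb$ is balanced, then
\eq{\label{cov}\E\,u(x)u(y)=\gamma(x-y).}

\begin{Le}\label{laws}
Let $\Pb$ be balanced and $\E|P(D)u|^2=0$. There exists a linear subspace $L$ with $P|_L=0$ that has the following property. Choose orthonormal coordinates in which $W=L^\perp$ is spanned by the first $n$ basis vectors. Then there is an $n\times n$ matrix $J$ of real fields, smooth in $x$, such that $\E J$ is the identity matrix and almost surely
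\eq{\sum_{j=1}^n\partial_jJ_{ij}=0,\qquad i=1,\ldots,n.}
\end{Le}
\begin{proof}
By~\eqref{cov} and Bochner's theorem, $\gamma(x)=\int e^{ix\cdot\xi}\,d\sigma(\xi)$ for a probability measure $\sigma$. All moments of $\sigma$ are finite because $\gamma$ is smooth. The left hand side of the identity
$$\int\gamma(x)e^{-\eps|x|^2}dx=\Big(\frac\pi\eps\Big)^{d/2}\int e^{-|\xi|^2/(4\eps)}\,d\sigma(\xi)$$
is positive and increases as $\eps$ decreases to zero. Therefore, $0\in\supp\sigma$.

Let $\mathcal I$ be the set of all real polynomials that vanish on $\supp\sigma$, and let $Z$ be the set of their common real zeros. Differentiating~\eqref{cov}, we get $\E|R(D)u|^2=\int|R|^2d\sigma$. Thus, a real polynomial $R$ belongs to $\mathcal I$ if and only if $R(D)u\equiv0$ almost surely. In particular, $P\in\mathcal I$. Consider the linear subspace
\eq{L=\{v\in\R^d\mid Z+\R v\subset Z\}.}
Since $0\in Z$, we have $L\subset Z$, and so $P|_L=0$.

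Let $\mathcal I_0$ consist of those elements of $\mathcal I$ that depend only on $\xi_1,\ldots,\xi_n$. Their set of common zeros is still $Z$. Indeed, let $R\in\mathcal I$ and $R(\zeta)\ne0$. Then the polynomial $\xi\mapsto R(\pi_W\xi+\pi_L\zeta)$ lies in $\mathcal I_0$ and does not vanish at $\zeta$. Here and below $\pi_W$ is the orthogonal projection onto $W$.

Take $R\in\mathcal I_0$ and an arbitrary real polynomial $S$. There are real polynomials $R_j$ such that
$$R(\xi)-R(\zeta)=\sum_{j=1}^n(\xi_j-\zeta_j)R_j(\xi,\zeta),\qquad R_j(\xi,\xi)=\partial_jR(\xi).$$
Define the fields
\eq{X_j(x)=R_j(D_x,-D_y)S(D_x)\big[u(x)u(y)\big]\Big|_{y=x},\qquad j=1,\ldots,n.}
Almost surely, $R(D)u=0$ and $R(-D)u=\overline{R(D)u}=0$. Consequently,
$$\sum_{j=1}^nD_jX_j=\big(R(D_x)-R(-D_y)\big)S(D_x)\big[u(x)u(y)\big]\Big|_{y=x}=0.$$
By~\eqref{cov}, the mean of $X=(X_1,\ldots,X_n)$ is the real vector
\eq{\label{flux}\E X=\int S\,\nabla R\,d\sigma\in W.}

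We claim that the vectors~\eqref{flux} span $W$. Let $v\in W$ be orthogonal to all of them. The choice $S=\partial_vR$ gives $\int(\partial_vR)^2d\sigma=0$, so $\partial_vR\in\mathcal I_0$ for every $R\in\mathcal I_0$. By induction and Taylor's formula, every $R\in\mathcal I_0$ vanishes on $Z+\R v$. Hence $v\in L$, and thus $v=0$. The rows of $J$ may now be chosen as linear combinations of the real parts of the vector fields $X$.
\end{proof}

Since $P\ne0$, we have $n\geq1$.

\begin{Le}\label{mono}
In the setting of Lemma~\ref{laws}, assume that $\Pb$ is ergodic, and let $\eps>0$. Then
\eq{\int\limits_{\Delta-\Delta}\gamma(x)\,dx\gtrsim R^{-\eps}|\Delta|}
uniformly over $R\geq1$ and compact sets $\Delta\subset\{x+z\mid x\in W,\ |x|\leq R,\ |z|\leq1\}$.
\end{Le}
\begin{proof}
In this proof, $C$ denotes constants that depend on $n$ only. Put
$$\rho=u^2*\chi_K,\qquad G=(u^2\,\mathrm{Id}-J)*\chi_K,\qquad g=\sum_{i,j}|G_{ij}|.$$
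By Lemma~\ref{erg}, we may fix $K$ so that $\E g\leq\eps$. We have $\E\rho=1$, and $\rho\asymp u^2$ by~\eqref{harnack}. Almost surely, $\partial_i\rho=\sum_j\partial_jG_{ij}$ for $i\leq n$.

Let $\vartheta$ be a smooth probability density on $W$ that is supported in $\{|y|\leq2\}$ and positive on $\{|y|\leq1\}$. Consider the fields
$$\rho_R(x)=\int\limits_W\rho(x+Ry)\vartheta(y)\,dy.$$
Integration by parts gives
$$R\,\partial_R\rho_R(0)=-\sum_{i,j}\int\limits_WG_{ij}(Ry)\,\partial_j\big(y_i\vartheta(y)\big)\,dy.$$
We apply Definition~\ref{bal} to the field $\rho(x)g(x+Ry)/\rho_R(x)$ at the points $x=0$ and $x=-Ry$. With $y$ ranging over $W$, we obtain
\eq{\label{transport}
\E\Big[\rho(0)\frac{|R\,\partial_R\rho_R(0)|}{\rho_R(0)}\Big]\leq C\int\limits_{|y|\leq2}\E\,\frac{\rho(0)g(Ry)}{\rho_R(0)}\,dy=C\,\E\Big[g(0)\int\limits_{|y|\leq2}\frac{\rho(Ry)}{\rho_R(Ry)}\,dy\Big].}
Split the ball $\{|y|\leq2\}$ into at most $C$ sets $Y$ of diameter at most one. For $y\in Y$ we have $\int_Y\rho(Ry')\,dy'\leq C\rho_R(Ry)$. So the last integral in~\eqref{transport} does not exceed $C$, and the whole expression does not exceed $C\eps$.

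We divide by $R$ and integrate with respect to $R$. Since $\rho_1(0)\asymp1$, this yields
$$\E[\rho(0)\log\rho_R(0)]\geq-C\eps\log R-O(1).$$
Jensen's inequality for the probability measure $\rho(0)\Pb$ and the bound $\rho(0)\lesssim1$ now give
$$\E\sqrt{\rho_R(0)}\gtrsim R^{-C\eps}.$$
Let $x\in W$, $|x|\leq R$, and $|z|\leq1$. Then $\rho_{3R}(-x)\gtrsim\rho_R(0)$. By~\eqref{harnack} and Definition~\ref{bal},
$$\E\big[u(x+z)\sqrt{\rho_{3R}(0)}\,\big]\gtrsim\E\big[u(x)\sqrt{\rho_{3R}(0)}\,\big]=\E\sqrt{\rho_{3R}(-x)}\gtrsim R^{-C\eps}.$$
Integrate this over $\Delta$ and use the Cauchy--Schwarz inequality together with $\E\rho_{3R}=1$:
$$R^{-2C\eps}|\Delta|^2\lesssim\E\Big(\int\limits_\Delta u\Big)^2=\int\limits_\Delta\int\limits_\Delta\gamma(x-y)\,dx\,dy\leq|\Delta|\int\limits_{\Delta-\Delta}\gamma.$$
Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

The subspace $W$ need not be homogeneous. The next lemma deals with this. From now on we use the original coordinates.

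\begin{Le}\label{vol}
Let $W$ be an $n$-dimensional subspace such that $P$ vanishes on $W^\perp$. Then $\mathcal H^n(W\cap B_r)\gtrsim r^{c(P)}$ for $r\geq1$.
\end{Le}
\begin{proof}
We may assume $a_1\leq\ldots\leq a_d$. Choose a basis $v_1,\ldots,v_n$ of $W$ in echelon form: the first non-zero coordinate of $v_j$ has number $i_j$, and $i_1<\ldots<i_n$. Let $q_j=a_{i_j}$. As $r\to\infty$, the vectors $r^{q_j}\delta_{1/r}v_j$ converge to linearly independent vectors of weights $q_j$. So $\delta_{1/r}W$ converges to a homogeneous subspace $W_0$ with $w(W_0)=\sum q_j$.

The polynomial $P$ vanishes on $(\delta_{1/r}W)^\perp=\delta_r(W^\perp)$, and hence on $W_0^\perp$. Therefore, $\sum q_j\geq c(P)$. Finally, for a small fixed $\eps_0$ and all $r\geq1$, the set $B_r$ contains the parallelepiped $\{\sum t_jv_j\mid|t_j|\leq\eps_0r^{q_j}\}$.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{corr}]
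Assume the contrary. Then there are functions $u_m$ of the stated form such that $\|P(D)u_m\|_{L_2}\leq\frac1m$, $\|u_m\|_{L_2}=1$, and~\eqref{correq} fails for all $K\geq2$. Let $\Pb_m$ be the image of the measure $u_m(y)^2\,dy$ under the map $y\mapsto T_yu_m\in\Omega$. For any field $g$,
$$\E_mg(x)=\int u_m(x+y)^2\,g(T_{x+y}u_m,0)\,dy,$$
so $\Pb_m$ is balanced. Moreover, $\E_m|P(D)u|^2\leq m^{-2}$ and $\E_mu(x)=\int u_m(y)u_m(x+y)\,dy$. A weak limit point of the sequence $\Pb_m$ is thus a balanced measure such that $\E|P(D)u|^2=0$ and $\int_{B_K}\gamma\leq C_0K^\alpha$ for all $K\geq2$.

Pick $\alpha'\in(\alpha,c(P))$. The functional
$$\Lambda(\Pb)=\int\limits_{\R^d}\gamma(x)(1+\|x\|)^{-\alpha'}dx$$
is affine, lower semicontinuous, and finite at this limit point. The condition $\E|P(D)u|^2=0$ defines a closed face of the set of balanced measures. The minimizers of $\Lambda$ on this face form a smaller non-empty closed face. By the Krein--Milman theorem, there exists an ergodic $\Pb$ with $\E|P(D)u|^2=0$ and $\Lambda(\Pb)<\infty$.

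Apply Lemmas~\ref{laws} and~\ref{mono} to this measure, with
$$\Delta=(W\cap B_r)+\{z\in L\mid|z|\leq1\},\qquad R=\sqrt d\,r^{|a|},\qquad r\geq1.$$
We have $\Delta-\Delta\subset B_{4r}$, and $|\Delta|\gtrsim r^{c(P)}$ by Lemma~\ref{vol}. Hence $\Lambda(\Pb)\gtrsim r^{c(P)-\alpha'-\eps|a|}$. For small $\eps$, the right hand side is unbounded as $r\to\infty$. This is a contradiction.
\end{proof}

\section{Proofs of the energy lemma and of the theorems}\label{S4}
\begin{proof}[\bf Proof of Lemma~\ref{energy}]
Let $u_r(x)=\int\psi(x-\delta_{1/r}y)\,d\nu(y)$ and $\Psi=\psi*\psi$. Put
$$e(r)=\|u_r\|_{L_2}^2=\iint\Psi\big(\delta_{1/r}(x-y)\big)\,d\nu(x)\,d\nu(y).$$
Since $\Psi$ is positive and continuous, it suffices to prove $e(r)\lesssim r^\alpha$.

Let $\Gamma_r(x)=\int u_r(y)u_r(x+y)\,dy$. By Plancherel's theorem,
$$\int\Gamma_r(x)\Psi(\delta_{1/K}x)\,dx=\frac{K^{|a|}}{(2\pi)^d}\int|\hat\psi(\xi)|^2|\hat\nu(\delta_{1/r}\xi)|^2|\hat\psi(\delta_K\xi)|^2d\xi\leq\|\psi\|_{L_1}^2\,e(Kr).$$
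Thus, $\int_{B_K}\Gamma_r\leq C_0e(Kr)$, where $C_0=\|\psi\|_{L_1}^2/\min_{B_1}\Psi$. Let $\eta$ be given by Lemma~\ref{corr} for this $C_0$.

For $r\leq1$, the assumption~\eqref{decay} implies
$$|P(\xi)\hat\nu(\delta_{1/r}\xi)|\leq Mr^{|a|}(1+\|\xi\|)^{k-|a|},$$
and so $\|P(D)u_r\|_{L_2}\lesssim Mr^{|a|}$. Recall that $\alpha<|a|$. Hence there is $r_0>0$, independent of $\nu$, such that $\|P(D)u_r\|_{L_2}\leq\eta\|u_r\|_{L_2}$ whenever $r\leq r_0$ and $e(r)\geq r^\alpha$. For every such $r$, Lemma~\ref{corr} provides $K\geq2$ with
$$r^{-\alpha}e(r)\leq(Kr)^{-\alpha}e(Kr).$$
We repeat this step until the radius exceeds $r_0$. Since $e\leq\max\Psi$, we arrive at $r^{-\alpha}e(r)\leq\max(1,r_0^{-\alpha}\max\Psi)$ for all $r>0$.
\end{proof}

We will apply Lemma~\ref{energy} to projections of local solutions.

\begin{Le}\label{local}
Let $E$ be a coordinate subspace, let $0<\alpha<c_\lambda(E)$, and let $\varphi\in C_0^\infty((0,1)^d)$ satisfy $0\leq\varphi\leq1$. There is a constant $C$ such that
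\eq{\iint\limits_{\|\pi_E(y-z)\|\leq r}\varphi(y)\varphi(z)\,d\nu(y)\,d\nu(z)\leq Cr^\alpha,\qquad r>0,}
for every non-negative measure $\nu$ on $(0,1)^d$ of mass at most one that solves $A(D)(\lambda\nu)=0$ there.
\end{Le}
\begin{proof}
Let $k_*=\prod k_j$ and $P_0(\xi)=\sum_j|A_j(\xi)\lambda|^{2k_*/k_j}$. This is a real homogeneous polynomial with zero set $V_\lambda$, and $P_0(D)\nu=0$. The polynomial $P=P_0^{|a|}$ has degree $k=2k_*|a|$. By the Leibniz formula,
$$P(D)(\varphi\nu)=\sum_\beta\frac1{\beta!}\,D^\beta\varphi\cdot(\partial^\beta P)(D)\nu.$$
If $\beta_1+\ldots+\beta_d<|a|$, then $P_0$ divides $\partial^\beta P$, and the corresponding term vanishes. In the other terms, $\partial^\beta P$ is homogeneous of degree at most $k-|a|$. Testing against $e^{-ix\cdot\xi}$, we get~\eqref{decay} for $\varphi\nu$, with $M$ independent of $\nu$.

The Fourier transform of the image of $\varphi\nu$ under $\pi_E$ is the restriction of $\widehat{\varphi\nu}$ to $E$. We have $w(E)\leq|a|$, $P|_E\ne0$, and $c(P|_E)=c_\lambda(E)$. So Lemma~\ref{energy} applies in the space $E$.
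\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{lower}]
We may assume that $F$ lies in an open set $U'$ that is relatively compact in $U$. We restrict all the measures to $U'$ and normalize them so that $\tau=|\mu|$ is a probability measure. Let $\lambda(x)=\frac{d\mu}{d\tau}(x)$.

\emph{Step 1: blow-ups.} For $\theta\in[0,1)^d$, let $\mathcal D_n$ be the partition of $\R^d$ into the boxes $Q=\theta+\delta_{2^{-n}}(z+[0,1)^d)$, $z\in\mathbb Z^d$. The map $S_Qx=\delta_{2^n}(x-\theta)-z$ sends $Q$ onto $[0,1)^d$. If $\tau(Q)>0$, let $\tau_Q$ be the image of $\tau|_Q/\tau(Q)$ under $S_Q$. Let $Q_n(x)$ be the box of $\mathcal D_n$ that contains $x$.

For natural $M$, the map $y\mapsto\delta_{2^M}y$ is ergodic on the torus. By the ergodic theorem and Fubini's theorem, we may fix $\theta$ with the following property. For $\tau$-almost every $x$ and every $M$, the points $S_{Q_{mM}(x)}x$, $m\geq0$, are equidistributed in $[0,1)^d$.

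By the martingale convergence theorem, for $\tau$-almost every $x$,
\eq{\label{lebesgue}\frac1{\tau(Q_n(x))}\int\limits_{Q_n(x)}|\lambda-\lambda(x)|\,d\tau\to0,\qquad\sup_n\frac{|\sigma_{j\beta}|(Q_n(x))}{\tau(Q_n(x))}<\infty.}
Test~\eqref{system} against $\phi\circ S_{Q_n(x)}$, where $\phi\in C_0^\infty((0,1)^d)$ and $n$ is large, and divide by $2^{nk_j}\tau(Q_n(x))$. By~\eqref{lebesgue}, the right hand side is $O(2^{-n})$. It follows that every weak limit point $\nu$ of the sequence $\tau_{Q_n(x)}$ on $(0,1)^d$ solves $A(D)(\lambda(x)\nu)=0$.

\emph{Step 2: most scales are good.} Take natural numbers $M\geq H\geq2$, a coordinate subspace $E$, and a rational $\alpha\geq0$. Let $Y=[2^{-H},1-2^{-H})^d$. A column in $Q\in\mathcal D_{mM}$ is the union of all boxes of $\mathcal D_{(m+1)M}$ that lie in $S_Q^{-1}Y$ and have a given projection onto $E$. A column is light if its measure $\tau$ is at most $2^{-M\alpha}\tau(Q)$, and heavy otherwise. We call the number $m$ $(E,\alpha)$-bad for $x$ if $x$ does not lie in a light column of $Q_{mM}(x)$.

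We claim that $\tau$-almost every $x$ has the following property. If $\alpha=0$ or $\alpha<c_{\lambda(x)}(E)$, then for every $H$ and all sufficiently large $M$, the set of $(E,\alpha)$-bad numbers has upper density less than $3d2^{-H}$.

By equidistribution, the numbers $m$ for which $x$ lies in no column have density $1-|Y|\leq2d2^{-H}$. If $\alpha=0$, there are no heavy columns, and the claim follows. Let $0<\alpha<\alpha'<c_{\lambda(x)}(E)$.

Denote by $p_m(x)$ the fraction of $\tau(Q_{mM}(x))$ carried by heavy columns. Let $I_m$ be the indicator of the union of all heavy columns in the boxes of $\mathcal D_{mM}$. The functions $I_m-p_m$ are bounded martingale differences, so their arithmetic means tend to zero almost everywhere. This holds simultaneously for all choices of the parameters, since there are countably many of them.

Choose $\varphi$ as in Lemma~\ref{local} with $\varphi=1$ on $Y$. For $Q=Q_{mM}(x)$ we have
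$$p_m(x)\leq2^{M\alpha}\sum_{\text{columns }\mathcal C\subset Q}\Big(\frac{\tau(\mathcal C)}{\tau(Q)}\Big)^2\leq2^{M\alpha}\iint\limits_{\|\pi_E(y-z)\|\leq2^{-M}}\varphi(y)\varphi(z)\,d\tau_Q(y)\,d\tau_Q(z).$$
The domain of integration is closed, so the integral is upper semicontinuous with respect to weak convergence of $\tau_Q$. By Step~1 and Lemma~\ref{local},
$$\limsup_{m\to\infty}p_m(x)\leq C2^{M(\alpha-\alpha')}.$$
The constant $C$ may depend on $x$ and $H$, but not on $M$. This proves the claim.

\emph{Step 3: a Frostman condition.} Fix natural numbers $M\geq H\geq2$ and $n_0$. For every coordinate subspace $E$, fix a rational $\alpha_E\in[0,w(E)]$. Let $G$ be the set of all $x$ such that, for every $E$ and every $n\geq n_0$, at most $3d2^{-H}n$ of the numbers $m=0,\ldots,n-1$ are $(E,\alpha_E)$-bad for $x$. Put $t_*=\max_ib_i/a_i$ and
\eq{s=\int\limits_0^{t_*}\alpha_{E_t}\,dt-t_*\Big(3d\,2^{d-H}|a|+\frac1M\Big).}
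We will show that $\tau(G\cap F)=0$ if $\dim_bF<s$.

Let $T$ be a large natural number. Let $R$ be a product of half-open dyadic intervals of lengths $2^{-\lceil Tb_i\rceil}$, shifted by $\theta$. Put $n=\lfloor t_*T/M\rfloor$ and $E(m)=E_{(m+1)M/T}$ for $0\leq m<n$. If $e_i\in E(m)$, then $(m+1)Ma_i\leq Tb_i$. Therefore, in each $Q\in\mathcal D_{mM}$, the box $R$ meets at most one column constructed for $E(m)$.

Let $X_m=2^{M\alpha_{E(m)}}$ on those of these columns that meet $R$ and are light for $\alpha_{E(m)}$, and let $X_m=1$ elsewhere. The function $X_m$ is constant on the boxes of $\mathcal D_{(m+1)M}$. Its $\tau$-average over any box of $\mathcal D_{mM}$ is at most $2$. Hence
$$\int\prod_{m<n}X_m\,d\tau\leq2^n\leq2^{t_*T/M}.$$
There are $2^d$ coordinate subspaces, so on the set $G\cap R$ we have
$$\log_2\prod_{m<n}X_m\geq M\sum_{m<n}\alpha_{E(m)}-M|a|\cdot2^d\cdot3d2^{-H}n.$$
The first term on the right is $T$ times a Riemann sum for $\int_0^{t_*}\alpha_{E_t}\,dt$. Consequently,
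\eq{\label{frostman}\tau(G\cap R)\leq2^{-T(s+o(1))},\qquad T\to\infty,}
uniformly in $R$.

Any $b$-box of size $r\in(2^{-T-1},2^{-T}]$ is covered by $3^d$ boxes $R$. Let $\dim_bF<s'<s$. By~\eqref{frostman}, the intersection of $G$ with any $b$-box of small size $r$ has measure at most $r^{s'}$. Summing over coverings of $F$, we get $\tau(G\cap F)=0$.

Finally, let $x$ have the property from Step~2, and let $\kappa_b(\lambda(x))>\dim_bF$. Choose $\alpha_E$ slightly less than $c_{\lambda(x)}(E)$, or $\alpha_E=0$ if $c_{\lambda(x)}(E)=0$. Then choose $H$, $M$, and $n_0$ large, in this order. For these parameters, $x\in G$ and $s>\dim_bF$. There are only countably many sets $G$, so the points $x\in F$ of this kind form a null set.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{sharp}]
Let $t_1<\ldots<t_p$ be the distinct values of $b_i/a_i$, and let $t_0=0$. Then $E_t=E_{t_j}$ for $t\in(t_{j-1},t_j]$. Let $L_j\subset E_{t_j}\cap V_\lambda$ be a homogeneous subspace with the largest value of $w$. Since $\int_0^\infty w(E_t)\,dt=|b|$, we have
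\eq{\label{Sigma}\Sigma:=\sum_{j=1}^p(t_j-t_{j-1})w(L_j)=|b|-\kappa_b(\lambda).}

\emph{Step 1: the measure $\nu$.} The construction consists of stages $s=1,2,\ldots$, and each stage consists of $p$ blocks. The $j$-th block of stage $s$ has number $l=(s-1)p+j$. Put
$$T_s=(s+s_0)!,\qquad R_0=1,\qquad R_l=2^{\lfloor t_jT_s\rfloor},\qquad\rho_l=2^{l+d+4}R_{l-1},\qquad r_l=2\sqrt d\,R_l.$$
If $s_0$ is large, every ratio $R_l/\rho_l$ is a power of two that is at least $2^s$. Moreover,
\eq{\label{ratio}\log_2(R_l/\rho_l)=(t_j-t_{j-1}+o(1))T_s,\qquad s\to\infty.}

Let $\Phi_M(\theta)=\sum_{|n|<M}(1-|n|/M)e^{in\theta}$ be the Fej\'er kernel. It satisfies $0\leq\Phi_M\leq M$ and $|\Phi_M'|\leq M^2$. Let $v$ run over an orthonormal basis of $L_j$ whose vectors have weights $q(v)$. Set
\eq{h_l(x)=\prod_v\Phi_{M_{l,v}}(\omega_{l,v}\cdot x),\qquad\omega_{l,v}=\rho_l^{q(v)}v,\qquad M_{l,v}=(R_l/\rho_l)^{q(v)}.}
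If $L_j=\{0\}$, then $h_l=1$. The function $h_l$ is a non-negative trigonometric polynomial with constant term one. Its frequencies lie in $L_j\cap B_{\sqrt dR_l}$. Their mutual distances with respect to $\|\cdot\|$ are at least $\rho_l/\sqrt d\geq2^{l+3}r_{l-1}$.

Let $\nu_0$ be a strictly positive Schwartz function with integral one and spectrum in $B_1$. To get one, convolve a non-negative function of this kind with a Gaussian. Put $\nu_l=\nu_0h_1\cdots h_l$. By induction, $\spec\nu_l\subset B_{r_l}$ and
\eq{\label{spectrum}\spec(\nu_l-\nu_{l-1})\subset(L_j+B_{r_{l-1}})\setminus B_{2^{l+2}r_{l-1}}.}
So the $\nu_l$ are probability densities whose Fourier transforms stabilize on compact sets. By L\'evy's theorem, they converge weakly to a probability measure $\nu$. If $\omega$ is a frequency of $h_l$, then $\hat\nu(\omega)=\hat\nu_l(\omega)$, and this number is the coefficient of $e^{i\omega\cdot x}$ in $h_l$.

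\emph{Step 2: the correction $g$.} Let $m(\xi)$ be the orthogonal projection of $\lambda$ onto $(\ker A(\xi))^\perp$. By the rank condition, $m$ is smooth outside the origin. It is invariant under $\delta_r$ and vanishes on each $L_j\setminus\{0\}$. Take $\chi\in C_0^\infty(\R^d)$ supported in $\{\frac12\leq\|\xi\|\leq2\}$ such that $\sum_{n\in\mathbb Z}\chi(\delta_{2^{-n}}\xi)=1$ for $\xi\ne0$. Define the functions $g_{l,n}$ by
$$\hat g_{l,n}(\xi)=m(\xi)\chi(\delta_{2^{-n}}\xi)\big(\hat\nu_l(\xi)-\hat\nu_{l-1}(\xi)\big).$$
Put $\eps=2^{-n}r_{l-1}$. By~\eqref{spectrum}, $g_{l,n}=0$ unless $\eps<2^{-l}$, so we assume this inequality.

The smooth function $m\chi$ vanishes on $L_j$. Hence $m\chi=\sum_{v'}(v'\cdot\xi)\,m_{v'}$, where $v'$ runs over an orthonormal basis of $L_j^\perp$ and $m_{v'}\in C_0^\infty(\R^d,\Co^N)$. Define $f$ by $\hat f(\xi)=(\hat\nu_l-\hat\nu_{l-1})(\delta_{2^n}\xi)$. Then $\|f\|_{L_1}\leq2$ and $\spec f\subset L_j+B_\eps$. In particular, $|v'\cdot\xi|\leq\sqrt d\,\eps$ on $\spec f$. By rescaling and Bernstein's inequality,
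$$\|g_{l,n}\|_{L_1}\lesssim\sum_{v'}\|\partial_{v'}f\|_{L_1}\lesssim\eps.$$
Thus, $\sum_n\|g_{l,n}\|_{L_1}\lesssim2^{-l}$, and the function $g=-\lambda\nu_0-\sum_{l,n}g_{l,n}$ is summable. The measure $\mu=\lambda\nu+g$ satisfies
$$\hat\mu=(\lambda-m)(\hat\nu-\hat\nu_0).$$
Therefore, $A\hat\mu=0$, and $\hat\mu$ vanishes near the origin.

\emph{Step 3: the dimension.} For a block $l$ of stage $s$, let $M'_{l,v}=2^{-s}M_{l,v}$. This is a natural number. Omitting the indices, we have
$$\int\Phi_{M'}(\omega\cdot x)\,d\nu(x)=\sum_{|n|<M'}\Big(1-\frac{|n|}{M'}\Big)\Big(1-\frac{|n|}M\Big)\geq(1-2^{-s})M'.$$
Since $\Phi_{M'}\leq M'$, the inequality $\Phi_{M'}(\omega\cdot x)\geq M'/2$ holds outside a set of $\nu$-measure at most $2^{1-s}$. Let $G_s$ be the set where it holds for all pairs $(l,v)$ of stage $s$. By the Borel--Cantelli lemma, $\nu$ is concentrated on $F=\bigcup_{s_1}\bigcap_{s\geq s_1}G_s$.

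Tile $\R^d$ with $b$-boxes of size $2^{-T_s}$. Let $x\in G_s$ and let $y$ lie in the same tile as $x$. If $v$ is one of the basis vectors of $L_j$ and $v_i\ne0$, then $b_i\geq t_ja_i=t_jq(v)$. So $|x_i-y_i|\leq R_l^{-q(v)}$ for such $i$, and therefore $|\omega\cdot(x-y)|\leq\sqrt d/M$. For large $s$, this gives
$$\Phi_{M'}(\omega\cdot y)\geq\frac{M'}2-\sqrt d\,2^{-s}M'\geq\frac{M'}4.$$

Let $\tilde h_s$ be the product of the functions $\Phi_{M'_{l,v}}(\omega_{l,v}\cdot x)$ over all pairs $(l,v)$ of stage $s$. By~\eqref{Sigma} and~\eqref{ratio}, we have $\tilde h_s\geq2^{T_s(\Sigma+o(1))}$ on every tile that meets $G_s$. On the other hand, $\int\nu_0\tilde h_s=1$ by the same separation of frequencies as in Step~1. The function $\nu_0$ is bounded away from zero on bounded sets, and each tile has volume $2^{-T_s|b|}$. Hence the part of $G_s$ inside any fixed ball meets at most
$$2^{T_s(|b|-\Sigma+o(1))}=2^{T_s(\kappa_b(\lambda)+o(1))}$$
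tiles. Thus, $\dim_bF\leq\kappa_b(\lambda)<|b|$. In particular, $F$ has zero Lebesgue measure, so $\mu|_F=\lambda\nu$. Theorem~\ref{lower} now gives $\dim_bF\geq\kappa_b(\lambda)$.
\end{proof}

\section{Generalizations and examples}\label{S5}
We first return to measures that are derivatives of a single distribution.

\begin{Le}\label{potential}
Let $P=(P_1,\ldots,P_N)$ consist of homogeneous polynomials of the same positive degree, and let $P(\xi)\ne0$ for all $\xi\in\R^d\setminus\{0\}$. The least dimension of a non-zero measure of bounded variation of the form $P(D)f$ equals $\min_{\lambda\ne0}\kappa(\lambda)$, where $\kappa$ is computed from the sets $V_\lambda=\{\xi\mid P(\xi)\in\Co\lambda\}$.
\end{Le}
\begin{proof}
The measure $\mu=P(D)f$ solves the system $P_i(D)\mu_j-P_j(D)\mu_i=0$. For $\xi\ne0$, the kernel of this constraint is $\Co P(\xi)$. So its rank is constant and its sets $V_\lambda$ are as stated. Theorem~\ref{lower} gives the lower bound.

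The set $V_{P(e_1)}$ contains the line $\R e_1$, so $\min\kappa<d$. Let $\mu$ be the measure that Theorem~\ref{sharp} provides for a minimizing $\lambda$. The bounded function $\hat f=|P|^{-2}\sum_j\hat\mu_j\overline{P_j}$ defines a tempered distribution $f$ with $P(D)f=\mu$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{example}]
Let $a_i=m_1\cdots m_d/m_i$, so that $a_1\leq\ldots\leq a_d$. Up to constant factors, the symbols of the operators~\eqref{hess} are $P_0=\sum_j\xi_j^{2m_j}$ and $P_{ij}=\xi_i^{m_i}\xi_j^{m_j}$. They satisfy the assumptions of Lemma~\ref{potential}.

If $\lambda_{ij}\ne0$ for some $i<j$, then $\xi_i\ne0$ on $V_\lambda\setminus\{0\}$. Otherwise $V_\lambda$ is the union of the coordinate axes. In both cases $V_\lambda$ contains no two-dimensional subspace. Therefore,
$$c_\lambda\big(\spn\{e_1,\ldots,e_j\}\big)\geq a_1+\ldots+a_{j-1}.$$
In the second case, the choice $L=\R e_j$ gives equality for every $j$. By~\eqref{kappa},
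$$\min_{\lambda\ne0}\kappa(\lambda)=\sum_{i=1}^{d-1}\frac{a_i}{a_{i+1}}=\sum_{i=1}^{d-1}\frac{m_{i+1}}{m_i}.$$
It remains to apply Lemma~\ref{potential}.
\end{proof}

The product of $\lambda$ and the Lebesgue measure on a subspace $W$ solves $A(D)\mu=0$ if and only if $W^\perp\subset V_\lambda$. So all flat solutions in this example have dimension at least $d-1$.

The simplest case is the pair $(\partial_1^4-\partial_2^2)f$, $\partial_1^2\partial_2f$ on the plane, where the least dimension is $\frac12$. Each stage of our construction first gathers the mass into a few horizontal strips of thickness $h$. Then it breaks each strip into squares of side $h$ that are somewhat less than $\sqrt h$ apart.

\paragraph{The plane.} Let $d=2$ and $a_1<a_2$. The only homogeneous lines are the two axes, so Lemma~\ref{potential} and formula~\eqref{kappa} leave three possibilities. If all the $P_j$ are proportional, the least dimension is $0$. If they are not, but the vectors $P(e_1)$ and $P(e_2)$ are proportional, it is $a_1/a_2$. In all other cases it is $1$.

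\paragraph{Generalized gradients.} Let $P_i=\xi_i^{m_i}$ and $a_i=m_1\cdots m_d/m_i$. If $\lambda_i\ne0$, then $\xi_i\ne0$ on $V_\lambda\setminus\{0\}$. So any non-zero homogeneous subspace of $V_\lambda$ is a line of weight $a_i$, and it can lie in $E_t$ only for $t\leq1/a_i$. Hence $\kappa(\lambda)\geq d-1$, which is the first assertion of Theorem~\ref{old}.

\paragraph{The intrinsic dimension.} For $b=a$ we have $\kappa_a(\lambda)=c_\lambda(\R^d)$. This value is attained by the flat solution on $L^\perp$, where $L$ is the minimizing subspace. Thus, flat measures are extremal for $\dim_a$, for every constraint. For the Euclidean dimension, the rank condition in Theorem~\ref{sharp} cannot be dropped. Indeed, the scalar equation $\partial_1\partial_2\mu=0$ has $\kappa=\frac12$ when $a=(1,2)$, whereas Theorem~\ref{lower} with $a=(1,1)$ gives $\dim\mu\geq1$.

\paragraph{General systems.} Since~\eqref{system} allows lower order terms, Theorem~\ref{lower} applies to any constant coefficient system whose equations have positive orders, with any choice of $a$. It also covers the systems
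$$\sum_{a\cdot\beta\leq k_j}D^\beta\big(A_{j\beta}(x)\mu\big)=0$$
with locally bounded Borel coefficients. In this case one applies the theorem to the vector measure with components $\mu$ and $A_{j\beta}\mu$. The critical dimension at a point $x$ is then computed from the frozen symbol $\sum_{a\cdot\beta=k_j}A_{j\beta}(x)\xi^\beta$.

\medskip
Our arguments lose an arbitrarily small power of the scale. They determine the dimension, but they do not give absolute continuity with respect to the Hausdorff measure of the critical dimension. We do not know whether the second assertion of Theorem~\ref{old} has an analog in the setting of Theorem~\ref{example} when the $m_j$ differ.

\end{document}
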